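\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{pro}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\newtheorem*{strong}{Strong realization conjecture}
\newtheorem*{local}{Local realization conjecture}

\newcommand{\Fp}{\mathbb F_p}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\U}{\mathcal U}
\newcommand{\bT}{\bar T}
\newcommand{\TT}{\mathbf T}
\newcommand{\bTT}{\bar{\mathbf T}}
\newcommand{\hH}{\widehat H}
\newcommand{\cst}{\underline}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Sq}{Sq}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\colim}{colim}

\begin{document}

\title{The Tate construction and realizability problems for spectra}
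\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
If the mod $p$ cohomology of a space lies in a finite stage of the Krull filtration of unstable modules, then it is locally finite. This was conjectured by N.~Kuhn, and its known proofs rest on mapping spaces and loop spaces. We show that it holds for every spectrum, at every prime and with no finiteness hypothesis. To do so we realize Lannes' functor $T$ by means of the Tate construction. We also prove Kuhn's local realization conjecture at the prime $2$, with an explicit bound. This is a Hopf invariant one theorem with coefficients in an arbitrary bounded module over the Steenrod algebra.
\end{abstract}

\maketitle

\section{Introduction}

Let $p$ be a prime and $A$ the mod $p$ Steenrod algebra. Homology and cohomology have coefficients in $\Fp$. One would like to know which $A$-modules occur as the cohomology of a space, and which as the cohomology of a spectrum.

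The second question offers fewer tools. The cohomology of a space has cup products, and from one space one can form others, such as its loop spaces and mapping spaces, whose cohomology is again constrained. For spectra the classical restriction is the Hopf invariant one theorem of J.~F.~Adams \cite{Ad}. This article shows that the restrictions predicted by N.~Kuhn in \cite{K1}, and recalled below, already hold for spectra.

\subsection{The realization conjectures of N.~Kuhn}

Let $\U$ be the category of unstable modules, $T$ Lannes' functor and $\bT$ its reduced version. The $n$th stage $\U_n$ of the Krull filtration consists of the modules killed by $\bT^{n+1}$. The objects of $\U_0$ are the \emph{locally finite} modules, those in which every element generates a finite submodule. Every finitely generated unstable module lies in some $\U_n$ (see Section~\ref{s:lannes}).

\begin{strong}[\cite{K1}]
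A space whose cohomology belongs to some $\U_n$ has locally finite cohomology.
\end{strong}

Let $t$ be the polynomial generator of $H^*B\Z/p$. For $k\le l\le\infty$, let $\Phi(k,l)$ be the subquotient of $H^*B\Z/p$ with basis the classes $t^{p^i}$, $k\le i\le l$. We give Kuhn's second conjecture in the form it has in \cite[\S1]{K2}.

\begin{local}[\cite{K1,K2}]
Let $p=2$, and let $M$ be a nonzero $A$-module concentrated in finitely many degrees. For $k$ large, no space or spectrum has cohomology $M\otimes\Phi(k,k+1)$.
\end{local}

For $M=\mathbb F_2$ this is Adams' theorem.

\subsection{The unstable approach}

Kuhn deduced from Adams' theorem the finitely generated case of the first conjecture, assuming that the Bockstein vanishes in high degrees \cite{K1}. L.~Schwartz removed this assumption by studying cup squares in iterated loop spaces \cite{S2}, and then proved the conjecture at $p=2$ under finiteness hypotheses \cite{S3}. F.-X.~Dehon and G.~Gaudens removed those hypotheses by working with profinite spaces \cite{DG}. Gaudens and Schwartz later found an argument for all primes.

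\begin{theo}[\cite{DG,GS}]\label{t:known}
The strong realization conjecture holds for spaces.
\end{theo}

The proofs have two steps. The first is \emph{Kuhn's reduction}: the space of maps from $B\Z/p$ to $X$ provides a realization of $\bT H^*X$, so that one may assume $H^*X\in\U_1$. The second step finds a contradiction. In \cite{DG} it comes from the Eilenberg--Moore spectral sequence. In \cite{GS} it comes from extending a map out of $\Sigma^sB\Z/p$ over $\Sigma^{s-1}K(\Z/p,2)$. Both steps use that $X$ is a space.

Towards the local conjecture, it is known that the module $M\otimes\Phi(k,k+2)$, made of three copies of $M$, is not the cohomology of a \emph{space} for large $k$ \cite{S2,K2}; see \cite{BHRS} for odd primes. The bound on $k$ grows when $M$ is suspended, so these results do not apply to spectra. As far as we know, the case of two copies has remained open even for spaces.

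\subsection{On the use of stable methods in non-realizability problems}

Call an $A$-module \emph{eventually unstable} if some suspension of it is unstable. Since $T$ and $\bT$ commute with suspension, they extend to such modules. Our first result concerns arbitrary spectra, which need not be bounded below or of finite type.

\begin{theo}\label{t:main}
Let $p$ be any prime, and let $X$ be a spectrum whose cohomology $M$ is eventually unstable. Suppose that there is an integer $c$ such that, for every $n\ge1$, the module $\bT^nM$ vanishes in degrees less than $n-c$. Then $M$ is locally finite.
\end{theo}

For spaces satisfying nilpotence and finiteness conditions, this refinement of Theorem~\ref{t:known} is due to Nguyen, Gaudens, Powell and Schwartz \cite{NGPS}. The hypothesis on $\bT^nM$ holds as soon as $\bT^nM=0$ for large $n$. We therefore obtain the strong realization conjecture for spectra.

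\begin{theo}\label{t:strong}
At every prime, a spectrum whose cohomology belongs to some $\U_n$ has locally finite cohomology. In particular, no infinite, finitely generated unstable module is the cohomology of a spectrum.
\end{theo}

The obstruction appears in a finite range of degrees.

\begin{cor}\label{c:trunc}
Let $N$ be an infinite, finitely generated, eventually unstable module. There is an integer $d$ such that no spectrum $X$ satisfies $H^*X/H^{>d}X\cong N/N^{>d}$. In particular, given a finite module $M\ne0$ and an integer $k\ge 0$, no spectrum has cohomology $M\otimes\Phi(k,l)$ for $l$ large.
\end{cor}

The proof of Theorem~\ref{t:main} replaces the mapping space by the Tate construction for the trivial action of $\Z/p$. The cohomology of this construction is much larger than $TM$, but the excess is invisible to bounded below objects and can be removed functorially. This gives a stable form of Kuhn's reduction. It also gives an action of the group $B\Z/p$ on the object realizing $TM$, and the contradiction comes from this action.

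At the prime $2$, a separate argument shows that two copies of $M$ are enough.

\begin{theo}\label{t:local}
Let $p=2$, and let $M$ be a nonzero $A$-module concentrated in an interval of degrees $[d,d+w]$. If $2^k>8(w+1)$, then no spectrum has cohomology $M\otimes\Phi(k,k+1)$. Thus the local realization conjecture is true.
\end{theo}

For $M=\mathbb F_2$ the condition reads $k\ge4$, which is sharp. The proof combines Adams' differential $d_2h_k=h_0h_{k-1}^2$ with the fact that $h_0$ never annihilates the identity of a nonzero bounded module. The analogue of this fact fails at odd primes. There we prove Corollary~\ref{c:trunc}, and make no claim about two copies.

\subsection{Organization of the article}

Section~\ref{s:modules} describes a stable counterpart of the profinite setting of \cite{DG}, and Section~\ref{s:lannes} recalls what we need about $T$. In Section~\ref{s:tate} we realize $T$ by the Tate construction. Theorem~\ref{t:main} and Corollary~\ref{c:trunc} are proved in Section~\ref{s:main}. Theorem~\ref{t:local} is proved in Section~\ref{s:local}, which can be read independently. The appendix contains the algebraic calculation behind Section~\ref{s:tate}.

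Several ideas are borrowed. The use of the cohomology of $K(\Z/p,2)$ comes from \cite{GS}, and the form of the reduction in Section~\ref{s:reduction} from \cite{K1,NGPS}. The appendix rests on the theorem of Adams, Gunawardena and Miller on the Singer construction \cite{AGM}, and is in the line of the calculations of Lannes and Zarati \cite{LZ}. Its case $M=\Fp$ is the algebraic input to the Segal conjecture for $\Z/p$, proved by Lin and Gunawardena. Its locally finite case corresponds to the extension of their theorem by Burklund and Subramanian \cite{BS}.

\section{Homotopy theory of cochain modules}\label{s:modules}

\subsection{Cochain modules}

Modules over $A$ are $\Z$-graded, with $(\Sigma M)^i=M^{i-1}$. Write $F(-,-)$ for the function spectrum, $\HH$ for the mod $p$ Eilenberg--Mac~Lane spectrum, and $\cA$ for the associative ring spectrum $F(\HH,\HH)$. Let $\cD$ be the stable $\infty$-category of left $\cA$-modules, with suspension written $C[1]$.

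For $C\in\cD$ put $H^iC=\pi_{-i}C$. Then $H^*C$ is an $A$-module, and the elements of $H^iC$ are the homotopy classes of maps $\cA[-i]\to C$. A spectrum $X$ gives the object $F(X,\HH)$, whose cohomology is $H^*X$. Let $\cD^+\subset\cD$ consist of the objects with $H^iC=0$ for $i\ll0$.

The functor $F(-,\HH)$ is an anti-equivalence from the thick subcategory of spectra generated by $\HH$ onto the compact objects of $\cD$. So $\cD$ is opposite to a category of profinite spectra. For a finite spectrum $Z$, the K\"unneth formula gives a natural $A$-linear isomorphism $H^*F(Z,C)\cong H^*Z\otimes H^*C$ for compact $C$. It extends to all $C$ by filtered colimits. By duality and passage to skeleta we obtain natural $A$-linear isomorphisms
\begin{equation}\label{e:kunneth}
H^*(Z\wedge C)\cong H_*Z\otimes H^*C,\qquad H^*F(Z,C)\cong H^*Z\otimes H^*C .
\end{equation}
In the first, $Z$ and $C$ are arbitrary and $H_iZ$ is placed in degree $-i$. In the second, $Z$ has finite skeleta and $C\in\cD^+$.

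\subsection{Realization of quotients}

Call an $A$-module $J$ \emph{acyclic} if $\Tor^A_i(\Fp,J)=0$ for all $i\ge0$.

\begin{lem}\label{l:ext}
If $J$ is acyclic and $Q$ is bounded below, then $\Ext^i_A(\Sigma^jJ,Q)=0$ for all $i$ and $j$.
\end{lem}

\begin{proof}
If $Q$ is concentrated in one degree, this group is $\Hom(\Tor_i^A(\Fp,\Sigma^jJ),Q)=0$. The vanishing follows for the quotients $Q/Q^{>d}$ and for their product. Finally, $Q$ is the kernel of a surjective endomorphism of $\prod_{d\ge0} Q/Q^{>d}$.
\end{proof}

\begin{lem}\label{l:quot}
Let $C\in\cD$, and let $q\colon H^*C\to Q$ be a surjection of $A$-modules with kernel $J$. In each of the following cases there is a map $C\to C'$ with $H^*C'=Q$ which induces $q$:
\begin{enumerate}
\item[(a)] $J$ is acyclic and $Q$ is bounded below;
\item[(b)] $H^*C$ vanishes in degrees less than $s$, and $Q=\Sigma^s\Fp$.
\end{enumerate}
\end{lem}

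\begin{proof}
Realize the action map $A\otimes J\to H^*C$ by a map from a free $\cA$-module to $C$, and let $C_1$ be its cofibre. There is an exact sequence
\[
0\to Q\to H^*C_1\to J_1\to0,\qquad J_1=\Sigma^{-1}\ker(A\otimes J\to J).
\]
If it splits, choose a retraction $H^*C_1\to Q$, whose kernel is isomorphic to $J_1$, and repeat. Provided that the sequence splits at every stage, the colimit of $C\to C_1\to C_2\to\cdots$ is the required object.

In case (a), the $n$th extension lies in $\Ext^1_A(J_n,Q)\cong\Ext_A^{n+1}(\Sigma^{-n}J,Q)$, which is zero by Lemma~\ref{l:ext}. In case (b), the map $A\otimes J\to J$ is bijective in degrees at most $s$. By induction, every $J_n$ vanishes in degrees less than $s$. Any graded linear retraction onto $\Sigma^s\Fp$ is then $A$-linear.
\end{proof}

Let $\cD'\subset\cD$ be the full subcategory of the objects which admit a surjection $q$ as in (a). It contains $\cD^+$.

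\begin{pro}\label{p:L}
The inclusion $\cD^+\subset\cD'$ has a left adjoint $L$. For any $q$ as in (a), the unit $C\to LC$ induces $q$.
\end{pro}

\begin{proof}
The fibre $Z$ of the map $C\to C'$ of Lemma~\ref{l:quot} has cohomology $J$. For $D\in\cD^+$, consider the conditionally convergent spectral sequence from $\Ext_A(J,H^*D)$ to the homotopy of the spectrum of $\cA$-linear maps $Z\to D$ \cite[IV.4.1]{EKMM}. It vanishes by Lemma~\ref{l:ext}. Hence $\Map(C',D)\to\Map(C,D)$ is an equivalence. This produces the adjoint, with $LC=C'$ \cite[5.2.7.8]{Lu}.
\end{proof}

\subsection{Local systems over $K(\Z/p,2)$}

Put $K=K(\Z/p,2)$ and $B=\Omega K=B\Z/p$. A \emph{local system} is a functor $Y\colon K\to\cD$, that is, an object of $\cD$ with an action of $B$. Let $f\colon *\to K$ be the base point, and write $H^*Y$ for the cohomology of the underlying object $f^*Y$. The constant system with value $C$ is denoted $\cst C$. Maps $\cst C\to\cst D$ correspond to maps $C\to F(K_+,D)$.

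The functor $f^*$ has a left adjoint $f_!$ and a right adjoint $f_*$, and $f^*f_!C\simeq B_+\wedge C$. By \eqref{e:kunneth}, the counit $f_!f^*Y\to Y$ gives a pairing, natural in $Y$,
\[
H_*B\otimes H^*Y\to H^*Y,\qquad b\otimes y\mapsto b\cdot y .
\]
If $Y$ is constant, the reduced homology $\bar H_*B$ acts by zero. The triangle identities give $1\cdot y=y$, and
\begin{equation}\label{e:free}
b\cdot(1\otimes m)=b\otimes m\quad\text{in }H^*f_!C=H_*B\otimes H^*C .
\end{equation}

\section{Review of Lannes' functor and the Krull filtration}\label{s:lannes}

Put $H=H^*B$, and let $\bar H$ be its augmentation ideal. Let $a$ generate $H^1$ and put $x=\beta a$. The functors $T$ and $\bT$ are left adjoint to $H\otimes-$ and $\bar H\otimes-$ on $\U$, and $TM=M\oplus\bT M$. The functor $T$ is exact and commutes with colimits, suspensions and tensor products \cite{La,S1}. By suspension, the adjunctions extend to eventually unstable modules.

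The unit $\eta\colon M\to H\otimes TM$ transposes to a map
\[
e\colon H_*B\otimes M\to TM .
\]
This map is onto. Indeed, if $I$ is its image then $\eta$ factors through $H\otimes I$, so the identity of $TM$ factors through $I$. We have $e(1\otimes m)=m$ and $e(\bar H_*B\otimes M)=\bT M$.

The free unstable module $F(1)$ is the submodule of $H$ with basis $a,x,x^p,x^{p^2},\dots$, and $\bT F(1)=\Fp$. The following results are due to Lannes, Schwartz and Kuhn; all three can be found in \cite[\S1]{K3}.

\begin{theo}\label{t:krull}
Let $M$ be an unstable module.
\begin{enumerate}
\item[(a)] $M$ is locally finite if and only if $\bT M=0$.
\item[(b)] If $M$ is finitely generated, then it lies in some $\U_n$.
\item[(c)] If $M\in\U_n$ with $n\ge1$, there are a module $N\in\U_0$ with an action of the symmetric group $\mathfrak S_n$ and a map $M\to(N\otimes F(1)^{\otimes n})^{\mathfrak S_n}$ whose kernel and cokernel lie in $\U_{n-1}$.
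\end{enumerate}
\end{theo}

We also need the fact, used in \cite{GS,NGPS}, that $H^*K$ is a reduced module. We state it as follows.

\begin{lem}\label{l:K}
The module $\bar H^*K$ embeds in a product of modules $\bar H^{\otimes n}$, $n\ge1$.
\end{lem}

\begin{proof}
The module $\bar H^*(B^r)$ is a sum of such modules. So it suffices to show that the intersection $I$ of the kernels of the maps $H^*K\to H^*(B^r)$, over all $r$ and all maps $B^r\to K$, is zero. This family of maps is closed under external sums, so $I$ is a Hopf ideal. A nonzero element of least degree in $I$ would be primitive.

Let $\iota$ be the fundamental class. For $p=2$ the primitives have basis the classes $(\Sq^{2^{i-1}}\cdots\Sq^1\iota)^{2^j}$ with $i,j\ge0$. For $p$ odd they have basis $\iota^{p^j}$, $Q_i\iota$ and $(Q_0Q_{i+1}\iota)^{p^j}$, where the $Q_i$ are Milnor's operations. In both cases the degrees are distinct. None of these classes is killed by $\iota\mapsto a_1a_2+x_3\in H^2(B^3)$.
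\end{proof}

\section{The Tate construction and Lannes' functor}\label{s:tate}

\subsection{Construction}

Put $\hH=H[x^{-1}]$. The coefficient of $ax^{-1}$ is an $A$-linear map $\res\colon\Sigma\hH\to\Fp$. The pairing $(z,h)\mapsto\res(zh)$ defines a surjection $\pi\colon\Sigma\hH\to H_*B$ with kernel $\Sigma H$. The following theorem is proved in the appendix.

\begin{theo}\label{t:tor}
For every eventually unstable module $M$, the surjection
\[
\rho_M=e\circ(\pi\otimes1)\colon\ \Sigma\hH\otimes M\longrightarrow TM
\]
has acyclic kernel.
\end{theo}

The fibres of $f\colon*\to K$ are classifying spaces of the finite group $G=\Z/p$. There is therefore a natural norm map $f_!C\to f_*C$, compatible with base change; see \cite[\S I.1]{NS} and \cite[\S4.2]{HL}. Its underlying map is the usual norm $C_{hG}\to C^{hG}$ for the trivial action. Let $\tau C$ be the fibre of $f_!C\to f_*C$. It is a local system whose underlying object is the shifted Tate construction $C^{tG}[-1]$.

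\begin{lem}\label{l:tate}
Let $C\in\cD^+$ and $M=H^*C$. The map $H^*\tau C\to H^*f_!C$ identifies with $\pi\otimes1\colon\Sigma\hH\otimes M\to H_*B\otimes M$.
\end{lem}

\begin{proof}
Let $\xi$ be a faithful complex character of $G$. The sequence $C_{hG}\to C^{hG}\to C^{tG}$ is the colimit over $n$ of the homotopy fixed points of
\[
S(n\xi)_+\wedge C\to C\to S^{n\xi}\wedge C .
\]
The $n$th stage is obtained by applying $F(-,C)$ to a cofibre sequence
\[
B^{-n\xi}\to \Sigma^\infty B_+\to F\bigl((S(n\xi)/G)_+,S^0\bigr)
\]
of spectra with finite skeleta, which does not depend on $C$. By \eqref{e:kunneth}, the long exact cohomology sequence for $C$ is the tensor product of $M$ with the one for $\HH=F(S^0,\HH)$. The latter is the classical $H$-linear exact sequence $0\to\Sigma H\to\Sigma\hH\to H_*B\to0$ of Tate cohomology.
\end{proof}

Suppose that $M=H^*C$ is eventually unstable. By Lemma~\ref{l:tate} and Theorem~\ref{t:tor}, the functor $\tau C\colon K\to\cD$ takes its values in $\cD'$. We define the local system
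\[
\TT C=L\circ\tau C .
\]

\begin{pro}\label{p:T}
\begin{enumerate}
\item[(a)] We have $H^*\TT C\cong TM$. For $m\in M\subset TM$ and $b\in H_*B$ we have $b\cdot m=e(b\otimes m)$.
\item[(b)] Let $Y$ be a local system whose cohomology $N$ is eventually unstable. There is a map of local systems $\varepsilon_Y\colon\TT f^*Y\to Y$ such that the induced map $TN\to N$ is the identity on $N$. If $Y$ is constant, the induced map vanishes on $\bT N$.
\end{enumerate}
\end{pro}

\begin{proof}
By Proposition~\ref{p:L}, the unit $\tau C\to\TT C$ induces $\rho_M$. Both $\rho_M$ and $\pi\otimes1$ are thus induced by maps of local systems, and commute with the action of $b$. Choose $z\in H^*\tau C$ with $(\pi\otimes1)z=1\otimes m$. Then \eqref{e:free} gives
\[
b\cdot m=\rho_M(b\cdot z)=e\bigl(b\cdot(1\otimes m)\bigr)=e(b\otimes m).
\]

For (b), the system $Y$ takes its values in $\cD^+$. So the composite $\tau f^*Y\to f_!f^*Y\to Y$ factors through $\TT f^*Y$. Since $\pi\otimes1$ is onto, the resulting map sends $e(b\otimes y)$ to $b\cdot y$. Both assertions follow.
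\end{proof}

Define $\bTT C$ by the fibre sequence of local systems
\begin{equation}\label{e:seq}
\bTT C\longrightarrow\TT C\xrightarrow{\ \varepsilon_{\cst C}\ }\cst C .
\end{equation}
It realizes the exact sequence $0\to\bT M\to TM\to M\to0$.

\subsection{Comparison with constant systems}

The system $\TT f^*Y$ depends only on the underlying object $D=f^*Y$. We can therefore compare $Y$ with a constant system through the maps
\begin{equation}\label{e:zigzag}
Y\xleftarrow{\ \varepsilon_Y\ }\TT D\xrightarrow{\ \varepsilon_{\cst D}\ }\cst D .
\end{equation}

\begin{cor}\label{c:rigid}
A local system whose cohomology is eventually unstable and locally finite is equivalent to a constant system.
\end{cor}

\begin{proof}
Here $\bT H^*Y=0$, so both maps in \eqref{e:zigzag} are equivalences.
\end{proof}

Under a weaker hypothesis, the bottom classes of $Y$ are still detected by constant systems.

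\begin{pro}\label{p:bottom}
Let $Y$ be a local system whose cohomology $N$ is eventually unstable. Suppose that $\bT^nN$ vanishes in degrees less than $s+n$ for all $n\ge0$. Then every nonzero map $\lambda\colon N\to\Sigma^s\Fp$ is induced by a map from $Y$ to a constant system with cohomology $\Sigma^s\Fp$.
\end{pro}

\begin{proof}
Let $D=f^*Y$, and realize $\lambda$ by a map $D\to D'$ using Lemma~\ref{l:quot}(b). Let $Y_1$ be the pushout of
\[
Y\xleftarrow{\ \varepsilon_Y\ }\TT D\longrightarrow\cst{D'},
\]
where the second map is $\varepsilon_{\cst D}$ followed by $\cst D\to\cst{D'}$.

The fibre $Z$ of $\varepsilon_Y$ has cohomology $\ker(TN\to N)\cong TN/N=\bT N$, which vanishes in degrees at most $s$. So the cofibre sequence $Z\to\cst{D'}\to Y_1$ gives an exact sequence
\[
0\to\Sigma^s\Fp\to H^*Y_1\to\Sigma^{-1}\bT N\to0 .
\]
Its terms vanish in degrees less than $s$, so it has an $A$-linear retraction $\lambda_1$. Hence
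\[
H^*Y_1\cong\Sigma^s\Fp\oplus\Sigma^{-1}\bT N .
\]
This module is eventually unstable, and $\bT^nH^*Y_1\cong\Sigma^{-1}\bT^{n+1}N$ for $n\ge1$. Thus $(Y_1,\lambda_1)$ satisfies the hypotheses of the proposition, with the same $s$. Evaluating the pushout square on $N\subset TN$ shows that the map $N\to H^*Y_1$ is $\lambda$ followed by the inclusion of $\Sigma^s\Fp$.

Repeating the construction gives a sequence $Y\to Y_1\to Y_2\to\cdots$. Its colimit has cohomology $\Sigma^s\Fp$, and the map from $Y$ induces $\lambda$. The colimit is constant by Corollary~\ref{c:rigid}.
\end{proof}

\section{Proof of Theorem~\ref{t:main}}\label{s:main}

We prove the theorem for the cohomology of any object $C$ of $\cD$. The case of a spectrum is $C=F(X,\HH)$. Suppose that $M=H^*C$ satisfies the hypotheses and is not locally finite.

\subsection{Kuhn's reduction}\label{s:reduction}

For $n\ge1$, let $s_n$ be the lowest degree in which $\bT^nM$ is nonzero, with $s_n=\infty$ if $\bT^nM=0$. By Theorem~\ref{t:krull}(a), $s_1$ is finite. Since $s_n-n\ge-c$, the function $s_n-n$ attains its minimum at some $n_0$.

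Replace $C$ by $(f^*\bTT)^{n_0-1}C$, whose cohomology is $\bT^{n_0-1}M$, and put $s=s_{n_0}$. We may then assume that
\begin{equation}\label{e:red}
(\bT M)^s\ne0,\qquad (\bT^{n+1}M)^i=0\quad\text{for all $n\ge0$ and $i<s+n$.}
\end{equation}

\subsection{Construction of the class $\alpha$}

Choose a nonzero linear form on $(\bT M)^s$. It defines an $A$-linear map $\lambda\colon\bT M\to\Sigma^s\Fp$. By \eqref{e:red} and Proposition~\ref{p:bottom}, $\lambda$ is induced by a map $\bTT C\to\cst D$ with $H^*D=\Sigma^s\Fp$. Pushing \eqref{e:seq} out along this map gives a cofibre sequence
\begin{equation}\label{e:W}
\cst D\longrightarrow W\longrightarrow\cst C\xrightarrow{\ \delta\ }\cst D[1]
\end{equation}
and a map $g\colon\TT C\to W$ over $\cst C$. Since $TM\to M$ is onto, we get an exact sequence
\[
0\to\Sigma^s\Fp\to H^*W\to M\to0 .
\]
The map $g_*$ restricts to $\lambda$ on $\bT M$.

As $\bT M=e(\bar H_*B\otimes M)$, there are $j>0$, $b\in H_jB$ and $m\in M^{s+j}$ such that $\lambda e(b\otimes m)\ne0$. Put $\alpha=g_*(m)$. Since its degree is not $s$, the class $\alpha$ is the only lift of $m$ to $H^*W$. Proposition~\ref{p:T}(a) gives
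\begin{equation}\label{e:nonzero}
b\cdot\alpha=g_*\,e(b\otimes m)=\lambda e(b\otimes m)\ne0 .
\end{equation}

\subsection{The contradiction}

The map $\delta$ is adjoint to a map $C\to F(K_+,D)[1]$. By \eqref{e:kunneth}, the latter induces an $A$-linear map
\[
\partial\colon M\to\Sigma^{s-1}H^*K .
\]
For $n\ge1$, adjunction and \eqref{e:red} give
\[
\Hom_A(M,\Sigma^{s-1}\bar H^{\otimes n})\cong\Hom_A(\bT^nM,\Sigma^{s-1}\Fp)=0 .
\]
By Lemma~\ref{l:K}, the component of $\partial$ in $\Sigma^{s-1}\bar H^*K$ is zero. The degree of $m$ is not $s-1$, so $\partial m=0$.

Represent $m$ by a map $\cA[-s-j]\to C$. The equality $\partial m=0$ says that the composite
\[
\cst{\cA}[-s-j]\longrightarrow\cst C\xrightarrow{\ \delta\ }\cst D[1]
\]
is null as a map of local systems. By \eqref{e:W}, the first map lifts to $W$. The lift sends the generator to a lift of $m$, which must be $\alpha$. Thus $\alpha$ comes from a constant system, and $b\cdot\alpha=0$. This contradicts \eqref{e:nonzero}, and proves Theorems~\ref{t:main} and~\ref{t:strong}.\qed

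\subsection{Proof of Corollary~\ref{c:trunc}}

Suppose that for every $d\ge0$ there is a spectrum $X_d$ with $H^*X_d/H^{>d}X_d\cong N/N^{>d}$. Choose a nonprincipal ultrafilter $\omega$ on $\mathbb N$, and form the object
\[
C=\colim_{S\in\omega}\ \prod_{d\in S}F(X_d,\HH)
\]
of $\cD$. Its cohomology is the degreewise ultrapower of $N$. This is $N$ itself, because $N$ is finite in each degree. By Theorem~\ref{t:krull}(b), $\bT^nN=0$ for large $n$. The argument above shows that $N$ is locally finite, hence finite, which is a contradiction. For the last assertion take $N=M\otimes\Phi(k,\infty)$.\qed

\section{Proof of Theorem~\ref{t:local}}\label{s:local}

In this section $p=2$ and $n=2^k>8(w+1)$. For a comodule $N$ over the dual Steenrod algebra $A_*$, write $E^{s,t}(N)=\Ext^{s,t}_{A_*}(\mathbb F_2,N)$, and put $E^{s,t}=E^{s,t}(\mathbb F_2)$. We use the following results of Adams \cite{Ad}; see also \cite[\S3.4]{Ra}.
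\begin{itemize}
\item $E^{1,*}$ has basis the classes $h_i\in E^{1,2^i}$. The class $h_i$ is that of the extension dual to $\Phi(i,i+1)$.
\item $E^{2,*}$ has basis the products $h_ih_j$ with $i\le j$ and $j\ne i+1$.
\item All linear relations among the triple products of the $h_i$ follow from commutativity and from $h_ih_{i+1}=0$, $h_ih_{i+2}^2=0$ and $h_{i+1}^3=h_i^2h_{i+2}$.
\item In the Adams spectral sequence of the sphere, $d_2h_k=h_0h_{k-1}^2$ for $k\ge4$.
\end{itemize}

\subsection{Two algebraic lemmas}

\begin{lem}\label{l:h0}
Let $P$ be a nonzero comodule concentrated in finitely many degrees. Then $h_0\cdot\mathrm{id}_P$ is nonzero in $\Ext^{1,1}_{A_*}(P,P)$.
\end{lem}

\begin{proof}
Let $Q$ be the $A$-module dual to $P$. If the class vanishes, then the projection of $Q\otimes\Phi(0,1)$ onto $Q\otimes\Phi(0,0)$ has an $A$-linear section
\[
y\otimes t\longmapsto y\otimes t+\phi(y)\otimes t^2 .
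\]
The linear map $\phi$ lowers degrees by one, so it is nilpotent. The total square $\Sq=\sum_i\Sq^i$ is an automorphism of the vector space $Q$, and $\Sq t=t+t^2$. The section commutes with $\Sq$, which gives
\[
\phi\circ\Sq=\Sq\circ\,\phi+\Sq .
\]
Thus the nilpotent map $\phi$ is conjugate to the invertible map $\phi+1$. This forces $Q=0$.
\end{proof}

\begin{lem}\label{l:indep}
Let $N$ be a comodule concentrated in degrees $[-w,w]$. If $y\in E^{1,1}(N)$ and $y'\in E^{2,1}(N)$ satisfy $h_{k-1}^2y+h_ky'=0$, then $y=0$ and $y'=0$.
\end{lem}

\begin{proof}
Consider the maps
\[
\mu_s\colon E^{s-2,1}(N)\oplus E^{s-1,1}(N)\to E^{s,n+1}(N),\qquad (y,y')\mapsto h_{k-1}^2y+h_ky' .
\]
They are natural in $N$ and commute with connecting maps. We must show that $\mu_3$ is injective.

Suppose first that $N$ is concentrated in one degree. We claim that $\mu_2$ is onto and $\mu_3$ is injective. In this case $\mu_s$ is a sum of copies of a map $E^{s-2,r}\oplus E^{s-1,r}\to E^{s,n+r}$ with $|r|\le w+1<2^{k-3}$.

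The equation $2^i+2^j=n+r$ with $i\le j$ forces $j=k$ or $i=j=k-1$. So $\mu_2$ is onto. The source of $\mu_3$ has a basis of monomials $h_i$ and $h_ih_j$ with indices at most $k-4$. Their images $h_ih_{k-1}^2$ and $h_ih_jh_k$ are distinct monomials which occur in none of Adams' relations. So $\mu_3$ is injective.

In general, argue by induction on the number of degrees in which $N$ is nonzero. There is an exact sequence $0\to N'\to N\to N''\to0$ in which $N''$ is the top degree of $N$. The map $\mu_2$ is onto for $N''$, and $\mu_3$ is injective for $N'$ and $N''$. By the four lemma, $\mu_3$ is injective for $N$.
\end{proof}

\subsection{The Adams differential}

Suppose that $H^*X\cong M\otimes\Phi(k,k+1)$. After a shift of $X$, the two copies of $M$ lie in degrees $[0,w]$ and $[n,n+w]$.

We first separate them. Give $X$ a cell structure. The cellular cycles in degree $w+1$ have a free complement in the integral cellular chains, and after a change of basis this complement is spanned by cells. Let $Y$ be the union of these cells and the $w$-skeleton. Its integral homology is that of $X$ in degrees at most $w$, and zero above. The mod $2$ group $H_{w+1}Y=\Tor(H_w(X;\Z),\mathbb F_2)$ is a quotient of $H_{w+1}X=0$. We obtain a cofibre sequence
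\[
\Sigma^{n-1}Y'\xrightarrow{\ \gamma\ }Y\longrightarrow X\longrightarrow\Sigma^nY'
\]
in which $H_*Y$ and $H_*Y'$ are nonzero and concentrated in degrees $[0,w]$.

Put $N=\Hom(H_*Y',H_*Y)$, a comodule concentrated in degrees $[-w,w]$. The Adams spectral sequence for maps from $Y'$ to $Y$ has
\[
E_2^{s,t}=\Ext_{A_*}^{s,t}(H_*Y',H_*Y)=E^{s,t}(N).
\]
The second equality holds because the comodules are bounded and $A_*$ is of finite type, so that the two cobar complexes agree. This spectral sequence is a module over that of the sphere \cite[\S2.3]{Ra}. We do not use its convergence. The map $\gamma$ is zero in homology, so the class $z\in E^{1,n}(N)$ of the extension $H_*X$ satisfies $d_2z=0$.

Let $u\colon H_*Y'\to H_*Y$ be the homology operation on $X$ whose transpose is $\Sq^n$. Since $n>w$, we have $\Sq^n(m\otimes t^n)=m\otimes t^{2n}$ for $m\in M$. So the transpose of $u$ is an $A$-linear isomorphism, and it identifies $H^*X$ with $H^*Y\otimes\Sigma^{-n}\Phi(k,k+1)$. Hence $u\in E^{0,0}(N)$ is an isomorphism of comodules, and $z=h_ku$. The Leibniz rule gives
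\[
0=d_2(h_ku)=h_{k-1}^2\cdot h_0u+h_k\cdot d_2u .
\]
By Lemma~\ref{l:indep}, $h_0u=0$. Composing with $u^{-1}$ gives $h_0\cdot\mathrm{id}_{H_*Y}=0$, which contradicts Lemma~\ref{l:h0}.\qed

\appendix

\section{Proof of Theorem~\ref{t:tor}}

A map of $A$-modules is a \emph{Tor-equivalence} if it induces an isomorphism on $\Tor^A_*(\Fp,-)$. Since $\rho_M$ is onto, Theorem~\ref{t:tor} says that $\rho_M$ is a Tor-equivalence. By suspension we may assume that $M$ is unstable. Let $\hat\eta\colon\hH\otimes M\to\hH\otimes TM$ be the $\hH$-linear extension of $\eta$. Then $\rho_M=(\res\otimes1)\circ\Sigma\hat\eta$.

\subsection{The Singer construction}

Define $\St\colon M\to\hH\otimes M$ by $\St(m)=\sum_i a^{-i}\otimes\Sq^im$ if $p=2$, and by
\[
\St(m)=\sum_i(-1)^i\bigl(x^{-i(p-1)}\otimes P^im-ax^{-i(p-1)-1}\otimes\beta P^im\bigr)
\]
if $p$ is odd. The sums are finite because $M$ is unstable. Let $RM\subset\hH\otimes M$ be the $\hH$-submodule generated by $\St(M)$. It is free over $\hH$ on the image of a basis of $M$. The Cartan formula gives $R(M\otimes M')=RM\otimes_{\hH}RM'$. The module $RM$ is the Singer construction for the group $\Z/p$.

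\begin{theo}[{\cite[Theorem 1.3 and \S2]{AGM}; see also \cite[\S3]{LR}}]\label{t:agm}
The subspace $RM$ is an $A$-submodule of $\hH\otimes M$, and $\res\otimes1\colon\Sigma RM\to M$ is a Tor-equivalence.
\end{theo}

\subsection{Tensor powers of $F(1)$}

\begin{lem}\label{l:F1}
The map $\rho_M$ is a Tor-equivalence for $M=F(1)^{\otimes n}$, $n\ge0$.
\end{lem}

\begin{proof}
We have $TF(1)=F(1)\oplus\Fp$. For $M=F(1)$ the map $\hat\eta$ is
\[
(\mathrm{id},\mu)\colon\hH\otimes F(1)\to(\hH\otimes F(1))\oplus\hH ,
\]
where $\mu$ is multiplication in $\hH$. At every prime,
\[
\St(a)=1\otimes a-ax^{-1}\otimes x,\qquad
\St(x^{p^i})=1\otimes x^{p^i}-x^{-p^i(p-1)}\otimes x^{p^{i+1}} .
\]
These elements are killed by $\mu$. Together with $1\otimes x$, which $\mu$ sends to a unit, they form an $\hH$-basis of $\hH\otimes F(1)$. Hence $\mu$ is onto, with kernel $RF(1)$.

Thus $\hat\eta$ respects the two-step filtrations given by
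\[
RF(1)\subset\hH\otimes F(1)\qquad\text{and}\qquad \hH\otimes F(1)\subset\hH\otimes TF(1).
\]
It is the inclusion on the submodules and an isomorphism on the quotients. All the submodules and quotients are free over $\hH$.

The map $\hat\eta$ for $F(1)^{\otimes n}$ is the $n$th tensor power, over $\hH$, of the map for $F(1)$. For the tensor product filtrations, its associated graded is a direct sum of inclusions
\[
R(F(1)^{\otimes j})\subset\hH\otimes F(1)^{\otimes j},\qquad 0\le j\le n .
\]
By Theorem~\ref{t:agm}, the associated graded of $\rho_M$ is a Tor-equivalence. The filtrations are finite, so $\rho_M$ is one too.
\end{proof}

\subsection{Induction on the Krull filtration}

For $M\in\U$ put $\theta_i(M)=\Tor_i^A(\Fp,\ker\rho_M)$, and put $\theta_{-1}=0$. The functor $M\mapsto\ker\rho_M$ is the kernel of a surjection between exact functors, so it is exact. Therefore $\theta_*$ sends short exact sequences to long exact sequences. It also commutes with suspensions and filtered colimits.

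A locally finite module is a filtered colimit of finite modules, and these are iterated extensions of suspensions of $\Fp$. Lemma~\ref{l:F1} thus gives
\begin{equation}\label{e:theta}
\theta_*(N\otimes F(1)^{\otimes n})=0\qquad\text{for }N\in\U_0,\ n\ge0 .
\end{equation}
In particular $\theta_*$ vanishes on $\U_0$.

Let $n\ge1$, and assume that $\theta_*$ vanishes on $\U_{n-1}$. Given $M\in\U_n$, choose $N$ as in Theorem~\ref{t:krull}(c) and put $V=N\otimes F(1)^{\otimes n}\in\U_n$. Then $\theta_*(M)\cong\theta_*(V^{\mathfrak S_n})$.

Since $T^nF(1)=F(1)\oplus\Fp^n$ and $T$ commutes with tensor products, we have $\bT^nV\cong N\otimes\Fp[\mathfrak S_n]$. This is a free $\Fp[\mathfrak S_n]$-module. The norm map $\nu\colon V\to V^{\mathfrak S_n}$ therefore becomes surjective after applying the exact functor $\bT^n$, so its cokernel lies in $\U_{n-1}$. Using \eqref{e:theta} we obtain
\[
\theta_i(M)\cong\theta_i(V^{\mathfrak S_n})\cong\theta_i(\operatorname{im}\nu)\cong\theta_{i-1}(\ker\nu).
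\]
As $\ker\nu$ lies in $\U_n$, induction on $i$ shows that every $\theta_i$ vanishes on $\U_n$.

Finally, an unstable module is the filtered colimit of its finitely generated submodules, each of which lies in some $\U_n$. So $\theta_*$ vanishes on $\U$.\qed

\end{document}
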